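\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{The Regularity Problem for Mourre's Commutator Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how regular a locally positive commutator $i[H,A]$ must be in order to exclude singular continuous spectrum. A square Dini condition suffices, and no weaker modulus of continuity does. As a consequence, Schr\"odinger operators whose potentials decay like $|x|^{-1}(\log|x|)^{-\alpha}$ have no singular continuous spectrum when $\alpha>1/2$, in any dimension and for any number of particles.
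\end{abstract}

\section{Introduction}

The subject of this paper began with Mourre \cite{M}. Let $H$ and $A$ be self-adjoint operators in a separable Hilbert space, $E$ the spectral measure of $H$, and $I$ a bounded open interval. The Mourre estimate on $I$ is
\begin{equation}\label{mourre}
E(I)\,i[H,A]\,E(I)\ \ge\ cE(I)+K,\qquad c>0,\quad K\ \text{compact}.
\end{equation}
Mourre showed that it rules out singular continuous spectrum in $I$, provided the second commutator $[[H,A],A]$ is suitably bounded. Since (\ref{mourre}) involves only one commutator, it is natural to ask how much of the second is needed.

We use the regularity classes of Amrein, Boutet de Monvel and Georgescu \cite{ABG}. For a bounded operator $S$ put
$$S(s)=e^{-isA}Se^{isA},\qquad \delta_S(s)=\|S(s)+S(-s)-2S\|.$$
Then $S\in C^1(A)$ if $S(s)$ is strongly $C^1$, and $S\in C^1_u(A)$ if it is $C^1$ in norm. We write $\dot S(s)$ for the derivative and $\dot S=\dot S(0)=i[S,A]$. Finally $S\in\mathcal C^{1,p}(A)$ if
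$$\int_0^1\Big(\frac{\delta_S(s)}{s}\Big)^p\,\frac{ds}{s}<\infty .$$
The operator $H$ belongs to one of these classes if $R=(H+i)^{-1}$ does. For $H\in C^1(A)$, the commutator in (\ref{mourre}) is the form on $D(H)$ given by
\begin{equation}\label{form}
(u,i[H,A]v)=-((H-i)u,\dot R(H+i)v).
\end{equation}
Inner products are linear in the second entry.

The best known form of Mourre's theorem assumes the Dini type condition $H\in\mathcal C^{1,1}(A)$, which implies $H\in C^1_u(A)$. It is proved in \cite{ABG} when $H$ has a spectral gap, and by Sahbani \cite{S} without a gap. The proof goes through the limiting absorption principle, and for that principle $\mathcal C^{1,1}(A)$ is optimal \cite[Appendix 7.B]{ABG}. But the failure of a resolvent bound does not produce singular continuous spectrum. Gol\'enia and Mandich \cite{GM} studied the class $C^1_u(A)$. They obtained propagation estimates and decay of the Fourier transforms of the spectral measures, and left the nature of the spectrum undecided. Thus we have:

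\begin{problem}
Does the Mourre estimate exclude singular continuous spectrum when $H$ is only of class $C^1_u(A)$? If not, what regularity is required?
\end{problem}

We answer both questions. The Dini condition turns out to be unnecessary:

\begin{theorem}\label{main}
Suppose $H\in C^1(A)\cap\mathcal C^{1,2}(A)$ and (\ref{mourre}) holds. Then $H$ has no singular continuous spectrum in $I$. If $K=0$, the spectrum in $I$ is purely absolutely continuous, and the spectral density of each $\psi\in D(A)$ is in $L^p_{loc}(I)$ for all $p<\infty$.
\end{theorem}

No spectral gap is assumed. In Section 4 we deduce Theorem \ref{main} from a result on unitary operators, which improves in the same way on \cite{FRT,ABC}.

\begin{theorem}\label{unitary}
Let $U\in C^1(A)\cap \mathcal C^{1,2}(A)$ be unitary with spectral measure $E$, and let $B=-iU^*\dot U=A-U^*AU$. Suppose $E(\Gamma)BE(\Gamma)\ge cE(\Gamma)$ for an open arc $\Gamma$ and some $c>0$. Then $U$ is purely absolutely continuous on $\Gamma$, and the spectral density of each $\psi\in D(A)$ is in $L^p_{loc}(\Gamma)$ for all $p<\infty$.
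\end{theorem}

The proof occupies Sections 2 and 3. Its regularization step resembles two observations used by Froese and Herbst \cite{FH} in their study of Kato's conjecture \cite{K} on positive commutators $i[f(P),g(Q)]$. (That conjecture has since been disproved by Frank and Ivanisvili \cite{FI}; nothing here depends on it.) The first is that a positive commutator means that an orbit under a unitary group is increasing. The second is that an increasing function, convolved with $\cosh^{-2}$, continues analytically to a strip and has positive imaginary part in the upper half of it. We borrow this kernel as our mollifier for the operator valued orbit $U(s)$. The positivity of Kato's kernel carries the Mourre estimate into the strip even though $B(s)$ need not be norm continuous.

Regularizing along the orbit is an idea from \cite{ABG}, and the resulting differential inequality for a resolvent matrix element $F$ is Mourre's. The new step is to use this inequality to bound $F'/F$ rather than $F$. That bound enters Hardy's identity for the means of $|F|^p$ through its square. Square Dini conditions play a similar role for quasiconformal maps \cite{C} and elliptic measure \cite{FJK}.

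The next theorem shows that the first question has a negative answer and that the exponent $2$ is sharp. Call $m:(0,1]\to(0,\infty)$ a \emph{modulus} if $m$ is nondecreasing, $m(0+)=0$, and $m(s)/s$ is nonincreasing. Let $P=-id/dx$ and let $Q$ be multiplication by $x$.

\begin{theorem}\label{example}
Let $m$ be a modulus with $\int_0^1m(s)^2ds/s=\infty$, and let $\gamma>0$. There is a self-adjoint $W$ in $L^2(\R)$ with $\|W\|\le\gamma$ such that, for $A=Q$, the operator $H=P+W$ is of class $C^1_u(A)$, the commutator $B=i[H,A]$ satisfies
$$\|B-1\|\le\gamma,\qquad \|B(s)-B\|\le m(|s|)\quad(0<|s|\le1),$$
and the spectrum of $H$ is purely singular continuous.
\end{theorem}

We prove Theorem \ref{example} in Section 5. In this example $\|\dot R(s)-\dot R\|=O(m(|s|))$. In general such a bound gives $\delta_R(s)=O(s\,m(s))$. Thus Theorems \ref{main} and \ref{example} together say that \emph{this bound and the Mourre estimate exclude singular continuous spectrum if and only if $\int_0^1m(s)^2ds/s<\infty$}. Taking $m(s)=(\log(e/s))^{-1/2}$ we see that $\mathcal C^{1,2}$ cannot be replaced by $\mathcal C^{1,p}$ for any $p>2$.

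In Section 6 we turn to Schr\"odinger operators. Let $X^1,\dots,X^N$ be nonzero subspaces which span $\R^n$, with orthogonal projections $\pi^\nu$. The two-body case is $N=1$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

\begin{theorem}\label{schr}
Let $H=-\Delta+\sum_\nu V_\nu(\pi^\nu x)$. Suppose each $V_\nu$ is a sum $V_{sr}+V_{lr}$ of bounded real functions on $X^\nu$, where $V_{lr}$ is $C^1$ and vanishes at infinity, and
$$\langle y\rangle|V_{sr}(y)|+|y\cdot\nabla V_{lr}(y)|\le\beta(|y|)$$
for a bounded nonincreasing $\beta$ with $\int_1^\infty\beta(r)^2dr/r<\infty$. Then $H$ has no singular continuous spectrum.
\end{theorem}

The theory of \cite{ABG} needs $\int_1^\infty\beta(r)dr/r<\infty$. For $\beta(r)\sim(\log r)^{-\alpha}$ this means $\alpha>1$, whereas we need only $\alpha>1/2$. In one dimension Kiselev \cite{Ki} has shown that $V=O(1/|x|)$ is enough. In higher dimensions we know of no earlier result which passes the Dini threshold using only such pointwise bounds. We do not claim that $1/2$ is optimal for local potentials.

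\section{Commutator positivity in a strip}

In this section and the next, $U$ is as in Theorem \ref{unitary}. The letter $C$ denotes constants independent of $\epsilon$ and $z$. Operator valued integrals are strong integrals.

The theorem is local, and multiplying $U$ by a number of modulus one does not change $B$. So we assume $1\in\Gamma$ and work near $1$. With $E=E(\Gamma)$ and $E^\perp=1-E$,
$$(u,Bu)\ge c\|Eu\|^2-2\|B\|\|Eu\|\|E^\perp u\|-\|B\|\|E^\perp u\|^2\ge \tfrac c2\|u\|^2-C\|E^\perp u\|^2 ,$$
and $\|E^\perp u\|\le C\|(1-U)u\|$. After multiplying $A$ by $8/c$ we therefore have
$$B\ge 4-C_0|1-U|^2,\qquad\text{where }|1-U|^2=2-U-U^*.$$
The orbit satisfies $\dot U(s)=iU(s)B(s)$, so $\|U(s)-U\|\le\|B\||s|$. Conjugating by $e^{isA}$ gives
\begin{equation}\label{orbit}
B(s)\ge 4-C_0|1-U|^2-C|s|,\qquad s\in\R .
\end{equation}

Put $\delta=\delta_U$ and
$$\omega(\epsilon)=\epsilon^{-2}\int_0^\epsilon\delta(s)ds=\int_0^\epsilon\frac{s^2}{\epsilon^2}\,\frac{\delta(s)}{s}\,\frac{ds}{s}.$$
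This function is bounded, since $\delta(s)\le2\|B\|s$. By the Schwarz inequality and by Young's inequality on the multiplicative group $(0,\infty)$,
\begin{equation}\label{omega}
\omega(0+)=0,\qquad\int_0^1\omega(\epsilon)^2\,\frac{d\epsilon}{\epsilon}<\infty .
\end{equation}

\begin{lemma}\label{moments}
If $(1+t^2)\ell\in L^1(\R)$ and $\int t\ell(t)dt=0$, then
$$\Big\|\int\ell(t)\big(U(\epsilon t)-U\big)dt\Big\|\le C_\ell\,\epsilon\,\omega(\epsilon).$$
\end{lemma}

\begin{proof}
Fix an even $\rho\in C_0^\infty(-1,1)$ with $\int\rho=1$, and let $S=\int\rho(t)U(\epsilon t)dt$. Its orbit is smooth in norm, and $\ddot S=\epsilon^{-2}\int\rho''(t)U(\epsilon t)dt$. Since $\rho$ and $\rho''$ are even and $\int\rho''=0$,
$$\|S-U\|+\epsilon^2\|\ddot S\|\le\int_0^1(|\rho(t)|+|\rho''(t)|)\,\delta(\epsilon t)dt\le C\epsilon\,\omega(\epsilon).$$
Both norms are constant along the orbit. By Taylor's formula,
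$$\|U(\epsilon t)-U-\epsilon t\dot S\|\le 2\|S-U\|+\tfrac12\epsilon^2t^2\|\ddot S\|\le C(1+t^2)\epsilon\,\omega(\epsilon).$$
Now integrate against $\ell$.
\end{proof}

Let $\phi(t)=\frac\pi8\cosh^{-2}(\pi t/4)$. As in \cite[Section 6]{FH}, if $f$ is bounded and increasing then $\phi*f$ is analytic for $|\im z|<2$, with $\im(\phi*f)(z)\,\im z\ge0$. Its value at $z=i$ is given by the kernel $k(t)=\phi(t-i)$. From
$$\tanh\tfrac\pi4(t-i)=\tanh\tfrac{\pi t}2-i\big(\cosh\tfrac{\pi t}2\big)^{-1}$$
we find
$$k=k_1-ik_2',\qquad k_1(t)=\tfrac\pi4\big(\cosh\tfrac{\pi t}2\big)^{-2},\qquad k_2(t)=\tfrac12\big(\cosh\tfrac{\pi t}2\big)^{-1}.$$
Both $k_1$ and $k_2$ are even probability densities. In particular $\int k=1$ and $\int tk(t)dt=i$. Define
$$U_\epsilon=\int k(t)U(\epsilon t)dt,\qquad B_\epsilon=\int k_2(t)B(\epsilon t)dt .$$
The operator $U_\epsilon$ is our substitute for $U(i\epsilon)$. It is smooth in norm as a function of $\epsilon>0$, and so is its orbit. Let $Z_\epsilon=\partial_\epsilon U_\epsilon-i\dot U_\epsilon$ be the defect in the Cauchy--Riemann equation.

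\begin{lemma}\label{reg}
For $0<\epsilon\le1$,
\begin{gather}
\|U_\epsilon-U(1-\epsilon B_\epsilon)\|\le C\epsilon(\omega(\epsilon)+\epsilon),\label{a}\\
B_\epsilon\ge4-C_0|1-U|^2-C\epsilon,\label{b}\\
\|Z_\epsilon\|\le C\omega(\epsilon).\label{c}
\end{gather}
\end{lemma}

\begin{proof}
Integration by parts gives
$$U_\epsilon=\int k_1(t)U(\epsilon t)dt-\epsilon\int k_2(t)U(\epsilon t)B(\epsilon t)dt .$$
Apply Lemma \ref{moments} to the first integral, and use $\|U(\epsilon t)-U\|\le C\epsilon|t|$ in the second. This proves (\ref{a}). Since $k_2\ge0$, (\ref{b}) follows by averaging (\ref{orbit}).

Differentiating the kernel in $U_\epsilon(s)=\epsilon^{-1}\int k((t-s)/\epsilon)U(t)dt$ gives
$$Z_\epsilon=-\epsilon^{-1}\int\ell(t)U(\epsilon t)dt,\qquad \ell=\big((t-i)k\big)' .$$
Here $\int\ell=0$ and $\int t\ell=-\int(t-i)k=0$. So (\ref{c}) follows from Lemma \ref{moments}.
\end{proof}

\begin{proposition}\label{quad}
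There is an $r\in(0,1/10]$ with the following property. Let $0<\epsilon\le r$, let $z=\lambda+i\eta$ belong to
$$D_\epsilon=\{|\lambda|<3r,\ -\epsilon<\eta<3r\},$$
and put $T=1-e^{iz}U_\epsilon$. Then for all $u$,
\begin{equation}\label{q}
2\re(u,Tu)\ge\tfrac12\|Tu\|^2+(\eta+2\epsilon)\|u\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{omega}), (\ref{a}) and (\ref{b}),
$$\|U_\epsilon u\|^2\le(1-8\epsilon+o(\epsilon))\|u\|^2+2C_0\epsilon\|(1-U)u\|^2 .$$
Since $\|e^{iz}U_\epsilon-U\|\le Cr$, we have $\|(1-U)u\|^2\le2\|Tu\|^2+Cr^2\|u\|^2$. Thus if $r$ is small,
$$\|U_\epsilon u\|^2\le e^{-4\epsilon}\|u\|^2+4C_0\epsilon\|Tu\|^2 .$$
Expanding $\|u-Tu\|^2=e^{-2\eta}\|U_\epsilon u\|^2$ we obtain
$$2\re(u,Tu)\ge(1-4C_0\epsilon e^{-2\eta})\|Tu\|^2+(1-e^{-2(\eta+2\epsilon)})\|u\|^2 .$$
The first coefficient is at least $1/2$ for small $r$. For the second, use $1-e^{-2t}\ge t$ on $[0,1/2]$.
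\end{proof}

\section{Proof of Theorem \ref{unitary}}

Fix a unit vector $\psi\in D(A)$. Constants may now depend on $\psi$. For $z=\lambda+i\eta$ with $\eta>0$ let
$$F(z)=(\psi,(1-e^{iz}U)^{-1}\psi).$$
Then $2\re F-1$ is the Poisson integral of the spectral measure $\mu_\psi$ at the point $e^{-\eta-i\lambda}$. In particular $F$ has no zeros. The main estimate is the following.

\begin{proposition}\label{logder}
There is a bounded function $\sigma$ on $(0,r]$ with $\sigma(0+)=0$ and $\int_0^r\sigma(\eta)^2d\eta/\eta<\infty$ such that
$$\eta\,\Big|\frac{F'(z)}{F(z)}\Big|\le\sigma(\eta),\qquad|\lambda|\le r,\quad0<\eta\le r.$$
\end{proposition}

\begin{proof}
Let $z\in D_\epsilon$ and write $\kappa=\eta+2\epsilon$. By (\ref{q}), $\re T\ge\kappa/2>0$, so $T$ has a bounded inverse $G$. Put $F_\epsilon(z)=(\psi,G\psi)$. Taking $u=G\psi$ and then $u=G^*\psi$ in (\ref{q}) gives
\begin{equation}\label{G}
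\re F_\epsilon\ge\tfrac14,\qquad \|G\psi\|^2\le\frac{2|F_\epsilon|}{\kappa},\qquad\|G^*\psi\|^2\le\frac{2|F_\epsilon|}{\kappa}.
\end{equation}
Since $\dot G=e^{iz}G\dot U_\epsilon G$, we have
$$\partial_\epsilon G=e^{iz}G(\partial_\epsilon U_\epsilon)G=i\dot G+e^{iz}GZ_\epsilon G .$$
Also $(\psi,\dot G\psi)=(iA\psi,G\psi)+(G^*\psi,iA\psi)$. Hence
$$|\partial_\epsilon F_\epsilon|\le\|A\psi\|(\|G\psi\|+\|G^*\psi\|)+C\omega(\epsilon)\|G\psi\|\|G^*\psi\| .$$
Let $L_\epsilon=\log F_\epsilon$, with the principal branch. By (\ref{G}),
\begin{equation}\label{dL}
|\partial_\epsilon L_\epsilon(z)|\le C\big(\kappa^{-1/2}+\omega(\epsilon)\kappa^{-1}\big),\qquad z\in D_\epsilon .
\end{equation}

The function $\partial_\epsilon L_\epsilon$ is analytic in $D_\epsilon$. Now restrict to $|\lambda|\le r$, $0<\eta\le r$. The closed disc of radius $(\eta+\epsilon)/2$ about $z$ lies in $D_\epsilon$, and on it $\kappa\ge(\eta+\epsilon)/2$. Cauchy's estimate and (\ref{dL}) give
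$$|\partial_\epsilon\partial_zL_\epsilon(z)|\le C\big((\eta+\epsilon)^{-3/2}+\omega(\epsilon)(\eta+\epsilon)^{-2}\big).$$
We integrate over $0<\epsilon<r$. As $\epsilon\to0$, $U_\epsilon\to U$ in norm, so $\partial_zL_\epsilon(z)\to F'(z)/F(z)$. At $\epsilon=r$ the function $\partial_zL_r$ is bounded on our rectangle, whose closure lies in $D_r$. Thus the estimate holds with
$$\sigma(\eta)=C\eta^{1/2}+C\int_0^r\frac{\eta\epsilon}{(\eta+\epsilon)^2}\,\omega(\epsilon)\frac{d\epsilon}{\epsilon}.$$
The integral is a multiplicative convolution with the kernel $t/(1+t)^2$, which is in $L^1(dt/t)$. The properties of $\sigma$ follow from (\ref{omega}), dominated convergence and Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Integrating Proposition \ref{logder} in $\eta$ and using $\sigma(0+)=0$, we get for every $\alpha>0$
\begin{equation}\label{crude}
|F(\lambda+i\eta)|\le C_\alpha\eta^{-\alpha},\qquad|\lambda|\le r,\quad 0<\eta\le r .
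\end{equation}
Fix $1<p<\infty$ and $0\le\chi\in C_0^\infty(-r,r)$, and set
$$M(\eta)=\int\chi(\lambda)|F(\lambda+i\eta)|^pd\lambda .$$
We use Hardy's identity $\Delta|F|^p=p^2|F|^p|F'/F|^2$. Together with Proposition \ref{logder} and (\ref{crude}) for $\alpha=1/p$, it gives
$$M''(\eta)=\int\chi\,\Delta|F|^pd\lambda-\int\chi''|F|^pd\lambda\le p^2\frac{\sigma(\eta)^2}{\eta^2}M(\eta)+\frac C\eta .$$
By Taylor's formula at $r$,
\begin{align*}
M(\eta)&=M(r)-(r-\eta)M'(r)+\int_\eta^r(t-\eta)M''(t)dt\\
&\le C+p^2\int_\eta^r\sigma(t)^2M(t)\frac{dt}t .
\end{align*}
Gronwall's inequality now yields
$$\sup_{0<\eta\le r}M(\eta)\le C\exp\Big(p^2\int_0^r\sigma(t)^2\frac{dt}t\Big)<\infty .$$

The Poisson integrals of $\mu_\psi$ converge weakly to $\mu_\psi$, and we have shown that near $1$ they are bounded in $L^p$. So $\mu_\psi$ has an $L^p$ density near $1$, and likewise near every point of $\Gamma$. Since $D(A)$ is dense, $U$ has no singular spectrum in $\Gamma$.
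\end{proof}

We remark that (\ref{crude}) used only $\omega(0+)=0$, which holds whenever $U\in C^1_u(A)$. Thus for that class $\mu_\psi$ still gives no weight to subsets of $\Gamma$ of Hausdorff dimension less than one.

\section{We can replace $H$ by its Cayley transform}

In this section we prove Theorem \ref{main}. Suppose first that $K=0$. The unitary operator
$$U=(H-i)(H+i)^{-1}=1-2iR$$
is in $C^1(A)\cap\mathcal C^{1,2}(A)$, and $B=-iU^*\dot U=-2U^*\dot R$. By (\ref{form}),
$$(u,Bu)=2(Ru,i[H,A]Ru).$$
If $u=E(I)u$, the right side is at least $2c\|Ru\|^2\ge c'\|u\|^2$ with $c'>0$, because $I$ is bounded. So Theorem \ref{unitary} applies on the image of $I$ under $\lambda\mapsto(\lambda-i)/(\lambda+i)$. This map is a diffeomorphism onto an arc, and the conclusions carry over to $H$.

For general $K$, let $\lambda\in I$ be a point which is not an eigenvalue. As an open interval $J$ shrinks to $\lambda$, $E(J)\to0$ strongly, so $\|E(J)KE(J)\|\to0$. For small $J$, (\ref{mourre}) therefore holds on $J$ with $c/2$ and $K=0$. It follows that the singular part of $E$ in $I$ is carried by the countable set of eigenvalues. This proves the theorem.

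\section{Proof of Theorem \ref{example}}

The operator $W$ returns a small part of an outgoing wave near $x=2^j$ to the incoming side. Each return is spread over an interval whose length is comparable to the distance jumped, and this keeps $[W,Q]$ small. The spectral analysis is in the spirit of Pearson's sparse potentials \cite{P,KLS}, and the last step is a version of an argument of Last and Simon \cite{LS}. We give all the details.

For $j\ge0$ let
$$J_j=[2\cdot2^j,3\cdot2^j],\qquad I_j=[3\cdot2^j,4\cdot2^j],\qquad l_j=7\cdot2^j,$$
so that $I_j-l_j=-I_j$. Let $(Y_ju)(x)=1_{I_j}(x)u(x-l_j)$. Put $\theta_j=\gamma_0m(2^{-j})$, where $0<\gamma_0\le1/49$ and $7\gamma_0m(1)\le\min(\gamma,1/2)$. Our assumption on $m$ says that $\sum\theta_j^2=\infty$. Define
$$W=\sum_{j\ge0}i\,2^{-j}\theta_j(Y_j-Y_j^*).$$
The terms act in the orthogonal subspaces $L^2(I_j\cup-I_j)$, so $\|W\|\le\gamma$.

Since $P(s)=P+s$ and $Y_j(s)=e^{-isl_j}Y_j$, we have $H(s)-H=\int_0^sB(t)dt$, with
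$$B=1+\sum_j7\theta_j(Y_j+Y_j^*).$$
Thus $\|B-1\|\le\min(\gamma,1/2)$. For $0<|s|\le1$, the two monotonicity properties of $m$ give
$$\|B(s)-B\|\le49\gamma_0\sup_jm(2^{-j})\min(1,2^j|s|)\le m(|s|).$$
It follows that $R(s)$ is $C^1$ in norm with $\dot R(s)=-R(s)B(s)R(s)$. So $i[H,Q]=B$ and $\|\dot R(s)-\dot R\|\le Cm(|s|)$.

There are no eigenvalues. Indeed if $Hu=\lambda u$, then $(u,(H(s)-H)e^{-isQ}u)=0$. Dividing by $s$ and letting $s\to0$ gives $(u,Bu)=0$, so $u=0$. It remains to show that there is no absolutely continuous spectrum.

Let $\tau_j=\sin\theta_j$, so that $0<\tau_j\le1/14$, and define
$$M_j(z)=\frac1{\cos\theta_j}\begin{pmatrix}1&\tau_je^{-izl_j}\\ \tau_je^{izl_j}&1\end{pmatrix}.$$

\begin{lemma}\label{transfer}
Suppose $u$ is locally absolutely continuous and $-iu'+Wu=zu$ for $|x|>2^{n+1}$. Then for $j\ge n$ we have $u=a_je^{izx}$ on $J_j$ and $u=b_je^{izx}$ on $-J_j$, where
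$$\binom{a_{j+1}}{b_{j+1}}=M_j(z)\binom{a_j}{b_j}.$$
\end{lemma}

\begin{proof}
The form of $u$ on $\pm J_j$ is clear, since $Wu=0$ there. For $x\in I_j$ put $f(x)=e^{-izx}u(x)$ and $g(x)=e^{-izx}u(x-l_j)$. The equation becomes
$$f'=2^{-j}\theta_jg,\qquad g'=-2^{-j}\theta_jf .$$
At the left end of $I_j$, $(f,g)=(a_j,e^{-izl_j}b_{j+1})$. At the right end, $(f,g)=(a_{j+1},e^{-izl_j}b_j)$. Hence
\begin{align*}
a_{j+1}&=a_j\cos\theta_j+\tau_je^{-izl_j}b_{j+1},\\
e^{-izl_j}b_j&=-\tau_ja_j+e^{-izl_j}b_{j+1}\cos\theta_j .
\end{align*}
Solving for $a_{j+1}$ and $b_{j+1}$ gives the result.
\end{proof}

\begin{lemma}\label{growth}
For fixed $n$, $\|M_{k-1}(\lambda)\cdots M_n(\lambda)\|\to\infty$ in measure on bounded subsets of $\R$ as $k\to\infty$.
\end{lemma}

\begin{proof}
It is enough to take $n=0$. Let $\zeta=e^{7i\lambda}$. The product $M_{j-1}\cdots M_0$ sends $(1,1)$ to $(\bar p_j,p_j)$, where $p_0=1$ and
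$$p_{j+1}=\frac{p_j(1+\tau_j\Theta_j)}{\cos\theta_j},\qquad\Theta_j=\zeta^{2^j}\,\frac{\bar p_j}{p_j}.$$
It follows that
$$\Theta_0=\zeta,\qquad\Theta_{j+1}=\zeta^{2^j}\frac{\Theta_j+\tau_j}{1+\tau_j\Theta_j}.$$
So $\Theta_j$ is a finite Blaschke product in $\zeta$, vanishing at $0$ to order at least $2^{j-1}$. On the unit circle $|\Theta_{j+1}'|\le2^j+\frac32|\Theta_j'|$, and by induction $|\Theta_j'|\le2^{j+1}$.

Let $g_j=\log(1+\tau_j\Theta_j)$. On the circle $|g_j|\le2\tau_j$ and $|g_j'|\le2^{j+2}\tau_j$. The Taylor coefficients of $g_k$ of order less than $2^{k-1}$ vanish. Thus in $L^2$ of the circle with normalized measure, for $j\le k$,
$$|(g_j,g_k)|\le2^{1-k}\|g_j'\|\|g_k\|\le16\cdot2^{j-k}\tau_j\tau_k .$$
With $\Sigma_k=\sum_{j<k}\tau_j^2$ this gives $\|\sum_{j<k}g_j\|^2\le48\Sigma_k$. On the other hand $-\log\cos\theta_j\ge\tau_j^2/2$, so
$$\log|p_k|\ge\tfrac12\Sigma_k+\re\sum_{j<k}g_j .$$
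By Chebyshev's inequality, $\log|p_k|\ge\Sigma_k/4$ outside a subset of the circle of measure at most $768/\Sigma_k$. Since $\Sigma_k\to\infty$, the lemma follows.
\end{proof}

We also need the following classical facts (see \cite{L} for the inequality). The Cauchy transform of a finite complex measure $\mu$ on $\R$ has boundary values a.e., and these exceed $t$ in modulus on a set of measure at most $C\|\mu\|/t$. If $\mu\ge0$, the imaginary part of the boundary value is $\pi$ times the density of the absolutely continuous part of $\mu$.

\begin{proof}[End of the proof of Theorem \ref{example}]
Let $\psi$ be supported in $[-X,X]$, where $X=2^{n+1}$. For $z=\lambda+i\eta$ with $\eta>0$, let $u=(H-z)^{-1}\psi$. Lemma \ref{transfer} provides $a_j(z)$ and $b_j(z)$ for $j\ge n$. If $\varphi_j$ is the indicator function of $[2^{j+1},2^{j+1}+1]\subset J_j$, then
$$(\varphi_j,(H-z)^{-1}\psi)=a_j(z)\,e^{iz2^{j+1}}\,\frac{e^{iz}-1}{iz}.$$
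The left side is the Cauchy transform of a measure of norm at most $\|\psi\|$. There is a similar formula for $b_j$. So all the $a_j$ and $b_j$ have boundary values for a.e.\ $\lambda$. Moreover, for each compact $\Lambda\subset\R\setminus2\pi\mathbb Z$,
\begin{equation}\label{weak}
|\{\lambda\in\Lambda:|a_j(\lambda)|>t\}|\le C_\Lambda\|\psi\|/t,\qquad j\ge n .
\end{equation}

The subspace $L^2(-X,X)$ reduces $W$ and $B$. Denote its inner product and norm by a subscript $X$. Pair the equation $-iu'+Wu-zu=\psi$ on $[-X,X]$ with $u$ and with $Qu$, and take imaginary parts. The results are
\begin{align}
2\im(\psi,u)&=|u(X)|^2-|u(-X)|^2+2\eta\|u\|_X^2,\label{flux}\\
(u,Bu)_X&=X\big(|u(X)|^2+|u(-X)|^2\big)+2\im(Qu,\psi)_X+2\eta(u,Qu)_X.\label{virial}
\end{align}
Suppose $a_n$ and $b_n$ have boundary values at $\lambda$. Since $B\ge1/2$, (\ref{virial}) shows that $\|u\|_X$ stays bounded as $\eta\to0$. Then (\ref{flux}) shows that the absolutely continuous part of the spectral measure of $\psi$ has density
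$$\big(|a_n(\lambda)|^2-|b_n(\lambda)|^2\big)/2\pi .$$

Suppose that $|a_n|>|b_n|$ on a set $\Lambda$ of positive measure. We can take $\Lambda$ compact and disjoint from $2\pi\mathbb Z$. For real $\lambda$,
$$M_{k-1}\cdots M_n=\begin{pmatrix}v&w\\ \bar w&\bar v\end{pmatrix},\qquad|v|^2-|w|^2=1,$$
and the norm of this matrix is $|v|+|w|\le2|v|$. Therefore, a.e.\ on $\Lambda$,
$$|a_k|=|va_n+wb_n|\ge\tfrac12\|M_{k-1}\cdots M_n\|\,(|a_n|-|b_n|).$$
By Lemma \ref{growth}, $|a_k|\to\infty$ in measure on $\Lambda$. This contradicts (\ref{weak}). So the spectral measure of every compactly supported $\psi$ is singular, and such $\psi$ are dense.
\end{proof}

We remark that the operators $H(s)$ form a norm $C^1$ family with derivative at least $1/2$, and their spectral measures are all carried by one null set. Thus spectral averaging can fail for strictly increasing $C^1$ families.

\section{Schr\"odinger operators}

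In this section we prove Theorem \ref{schr}. Let $A=\frac12(Q\cdot P+P\cdot Q)$ be the generator of dilations. Then $P(s)=e^sP$, and a multiplication operator $w(x)$ has orbit $w(e^{-s}x)$. Let $\HH^k$ be the Sobolev space of order $k$, and let $\|\cdot\|_k$ be the norm of operators from $\HH^k$ to $\HH^{-k}$. The operators $e^{isA}$, $|s|\le1$, are uniformly bounded on each $\HH^k$. We take $|s|\le1$ throughout and put
$$m(s)=s^{1/2}+\beta(s^{-1/2}).$$
This function is nondecreasing, $m(0+)=0$, and $\int_0^1m(s)^2ds/s<\infty$.

\begin{lemma}\label{pot}
Let $V=V_\nu$, acting in $L^2(X^\nu)$. Then $\dot V=i[V,A]$ is compact from $\HH^1$ to $\HH^{-1}$, and $\|\dot V(s)-\dot V\|_2\le Cm(|s|)$.
\end{lemma}

\begin{proof}
For $k=1,2$ we have $\|\langle y\rangle^{-k}A^ku\|\le C\|u\|_{\HH^k}$. Differentiating $(e^{isA}u,we^{isA}v)$ for Schwartz functions $u$ and $v$, we find that a bounded function $w$ satisfies
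\begin{equation}\label{w}
\|\dot w(s)\|_1\le C\|\langle y\rangle w\|_\infty,\qquad\|\ddot w(s)\|_2\le C\|\langle y\rangle^2w\|_\infty
\end{equation}
whenever the right sides are finite.

Now $\dot V=\dot V_{sr}-y\cdot\nabla V_{lr}$. For $\rho\ge1$, split each of the functions $V_{sr}$ and $y\cdot\nabla V_{lr}$ into its parts in $|y|\le\rho$ and $|y|>\rho$. This gives $\dot V=N_0+N_1$, and by (\ref{w}),
$$\|N_0(s)-N_0\|_2\le C\rho|s|,\qquad\|N_1(s)\|_1\le C\beta(\rho).$$
The choice $\rho=|s|^{-1/2}$ proves the estimate.

The operator $N_0$ is a finite sum of terms $w$, $wP_j$ and $P_jw$ with $w$ bounded and compactly supported. By Rellich's theorem it is compact from $\HH^1$ to $\HH^{-1}$. Letting $\rho\to\infty$ shows that $\dot V$ is compact as well.
\end{proof}

Dilations respect the decomposition $\R^n=X^\nu\oplus(X^\nu)^\perp$, and $|\pi^\nu P|\le|P|$. So the norm bounds of Lemma \ref{pot} remain true in $L^2(\R^n)$. With $\dot H=2P^2+\sum_\nu\dot V_\nu$ and $X_s=H(s)-H$, they give
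$$\|X_s\|_1\le C|s|,\qquad\|X_s-s\dot H\|_2\le C|s|\,m(|s|).$$
Since the potential is bounded, $R$ maps $L^2$ to $\HH^2$ and $\HH^{-2}$ to $L^2$, and $R(s)$ is uniformly bounded from $\HH^{-1}$ to $\HH^1$. The resolvent identity
$$R(s)-R=-RX_sR+RX_sR(s)X_sR$$
then yields
$$\|R(s)-R+sR\dot HR\|\le C|s|\,m(|s|).$$
Thus $H\in C^1(A)$, $i[H,A]=\dot H$, and $\delta_R(s)\le Cs\,m(s)$. In particular $H\in\mathcal C^{1,2}(A)$.

Finally we use the $N$-body Mourre estimate of \cite{PSS}, in the form given in \cite{FH0}. It states the following. Suppose that for each $\nu$ the operator $V_\nu$ is compact from $\HH^2(X^\nu)$ to $L^2(X^\nu)$, and $i[V_\nu,A]$ is compact from $\HH^2(X^\nu)$ to $\HH^{-2}(X^\nu)$. Then the thresholds of $H$ form a closed countable set, and every other real number has a neighborhood $I$ on which (\ref{mourre}) holds.

The first hypothesis holds because $V_\nu$ is bounded and vanishes at infinity, and the second follows from Lemma \ref{pot}. By Theorem \ref{main}, the singular continuous part of $E$ is carried by the thresholds. These form a countable set, so that part is zero. This completes the proof.

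\end{document}
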